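# Highly connected bounded-degree expanders in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d$ we construct arbitrarily large $d$-dimensional simplicial complexes of bounded vertex degree that are robustly $(d-1)$-connected: after any $s$ vertices are deleted, the $(d-1)$-skeleton on all but $O(s)$ vertices can still be contracted in what remains. These complexes are coboundary expanders in every degree below $d$ for all coefficient groups simultaneously, with a single constant. This includes the integers and, in degree one, all non-abelian groups. Earlier bounded-degree constructions work only for restricted coefficients and are not simply connected.

## 1. Introduction

### 1.1. Results

Let $X(0)$ be the vertex set of a simplicial complex $X$, and $X^{(i)}$ its $i$-skeleton. For $S\subseteq X(0)$, let $X-S$ be the subcomplex induced on the other vertices.

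A bounded-degree graph is an expander when deleting any $s$ vertices leaves a component containing all but $O(s)$ vertices. We use the direct analogue in higher dimensions.

**Definition.** A finite $d$-dimensional complex $X$ is a *$C$-homotopy expander* if every $S\subseteq X(0)$ is contained in a set $T\subseteq X(0)$ with $|T|\le C|S|$ such that the inclusion
$$(X-T)^{(d-1)}\hookrightarrow X-S$$
is null-homotopic. The choice $T=X(0)$ is allowed.

**Theorem 1.** *For every $d\ge1$ there are constants $C,D$ and pure $d$-dimensional simplicial complexes $X_t$, $t\ge1$, with $\Theta(t^{10})$ vertices, such that every vertex lies in at most $D$ simplices and every $X_t$ is a $C$-homotopy expander.*

Taking $S=\emptyset$ shows that $X_t$ is $(d-1)$-connected. Write $\|c\|$ for the number of simplices in the support of a cochain $c$. As usual, the coboundaries in degree zero are the constants.

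**Corollary 2.** *The complexes $X_t$ are coboundary expanders over every group, with constant $1/(CD)$.*

*(a) For every abelian group $\Lambda$, every $0\le i<d$ and every $c\in C^i(X_t;\Lambda)$,*
$$\min_b\|c-\delta b\|\le CD\,\|\delta c\|.$$

*(b) Let $d\ge2$ and let $\Lambda$ be any group. Suppose $c$ labels the oriented edges by elements of $\Lambda$, with $c(vu)=c(uv)^{-1}$, and $c(uv)c(vw)c(wu)\neq1$ on exactly $s$ triangles. Then there is $b:X_t(0)\to\Lambda$ with $c(uv)=b(u)^{-1}b(v)$ on all but at most $CDs$ edges.*

Since the complexes are pure and of bounded degree, the same holds for the usual weighted norms, with another constant. We also obtain a waist inequality for arbitrary polyhedral targets.

**Corollary 3.** *There is $\gamma=\gamma(d)>0$ such that every continuous map from $X_t$ to any finite simplicial complex of dimension less than $d$ has a fibre meeting at least $\gamma|X_t(0)|$ closed simplices.*

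### 1.2. Previous work

Lubotzky and Meshulam [LM] used random Latin squares to construct two-dimensional $\mathbb F_2$-coboundary expanders of bounded edge degree. Lubotzky, Luria and Rosenthal [LLR] extended this to all dimensions. The vertex degrees in these examples are unbounded. Following Gromov [G], Lubotzky and Meshulam asked for examples of bounded vertex degree. The best results for bounded vertex degree were the following.

* Kaufman, Kazhdan and Lubotzky [KKL] and Evra and Kaufman [EK] constructed cosystolic expanders. This weaker notion permits nonzero cohomology. It was extended to arbitrary coefficients in [KM, DD].
* Chapman and Lubotzky [CL] constructed $\mathbb F_2$-coboundary expanders in dimension two.
* Coboundary expansion in degree one is known for a finite group of coefficients chosen before the complexes [DDL, BLM, KOW]; see also [DOV].
* A preprint of OpenAI from September 2026 [O] constructs $\mathbb F_2$-coboundary expanders in every dimension.

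These examples are congruence quotients and have nontrivial connected finite covers. Each therefore has coboundary expansion zero over some finite group. For instance, the complexes of [O] have $H^1(X;\mathbb F_q)\ne0$ for their defining prime $q$, and $H^2(X;\mathbb Z)\neq0$. Dikstein, Liu and Wigderson [DLW] point out that the known bounded-degree approach cannot handle all groups simultaneously. The sparse combinatorial coboundary expanders of [DLW] and of Hopkins and Ray [HR] have unbounded degree.

Theorem 1 removes the restriction on coefficients and replaces vanishing cohomology by vanishing homotopy. To my knowledge, simple connectivity and Corollary 2(b) are new already for $d=2$, and the case $\Lambda=\mathbb Z$ is new for every $d\geq3$. The case $\Lambda=\mathbb F_2$ recovers the theorems of [CL, O] by a different method. Our constants are not explicit, and we make no claim about the spectra of links.

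### 1.3. Method

Instead of taking larger and larger covers, we fix a compact space and stretch its metric. There are three steps.

1. We glue three arithmetic spaces so that their fundamental groups kill one another (§3). Each space carries a foliation of codimension 10. When the transverse directions are stretched by a factor $t$, the glued space keeps bounded local geometry (§4, §6).
2. Using $d+1$ commuting random walks with spectral gap, we push any $d$-dimensional complex off any small set (§5).
3. Because the homotopy type is fixed and simply connected, the remaining homotopy groups below dimension $d$ can be killed with fibres of bounded size (§7).

The stretching is Roe's warped cone construction [R], which Vigolo [V] used to produce expander graphs. Step 2 is in the spirit of Gromov's random fillings [G], the heavy faces of [KKL, EK], and the random flats of Leuzinger and Young [LY]. Step 3 is a finite version of Serre's path fibration method.

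Throughout, $d$ is fixed. Constants in $O(1)$, $\lesssim$ and $\asymp$ may depend on $d$ and on fixed choices. They never depend on $t$ or on the subsets under consideration.

## 2. Proofs of the corollaries

Write $X=X_t$, and let $T(S)$ be a set given by the definition.

*Proof of Corollary 2.* Form $S$ by choosing one vertex from each simplex on which the cocycle equation fails, and put $T=T(S)$. Then $c$ is a cocycle on $X-S$.

In (a), its restriction to $(X-T)^{(d-1)}$ is a pullback by a null-homotopic map, so it equals some $\delta b$. In (b), every closed edge path in $X-T$ is null-homotopic in $X-S$, so the product of the labels along it is $1$. Hence $c(uv)=b(u)^{-1}b(v)$ on $X-T$ for some $b$.

In both cases extend $b$ to $X$. Disagreements occur only on simplices meeting $T$, and there are at most $D|T|\le CD|S|$ of these. ∎

*Proof of Corollary 3.* Suppose every fibre of $f:X\to Q$ meets at most $m$ closed simplices. By compactness, we can subdivide $Q$ so that the preimage of each closed vertex star $\operatorname{St}(v)$ also meets at most $m$ simplices. Let $S_v$ be the set of their vertices. For a simplex $\tau$ of $Q$ of positive dimension, define inductively
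$$S_\tau=\bigcup_{\emptyset\neq\sigma\subsetneq\tau}T(S_\sigma).$$
All these sets have size at most $C'm$, where $C'$ depends only on $d$ and $C$.

Suppose $C'm<|X(0)|$. The dual cone $\sigma^*$ in the barycentric subdivision of $Q$ is the cone over $\bigcup_{\tau\supsetneq\sigma}\tau^*$. Descending induction gives a map $g:Q\to X$ with $g(\sigma^*)\subseteq X-S_\sigma$. Indeed, the base of the cone is mapped into $X-T(S_\sigma)$, so it contracts in the nonempty complex $X-S_\sigma$.

The sets $v^*\subseteq\operatorname{St}(v)$ cover $Q$, and $fg(v^*)$ misses $\operatorname{St}(v)$. Thus $fg$ has no fixed point. But $g$ is null-homotopic because $X$ is $(d-1)$-connected. So $fg$ has Lefschetz number $1$, a contradiction. ∎

## 3. Three arithmetic spaces

### 3.1. The groups

Let $k=\mathbb Q(\sqrt[3]{2})$, which has one real place and one complex place. Consider the $k$-groups
$$\mathbf G_0=\operatorname{Spin}_6,\qquad \mathbf G_1=\operatorname{SU}_6,\qquad \mathbf G_2=\operatorname{Spin}_7.$$
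The spin groups are those of the forms $\sum x_i^2$. The unitary group is that of $\sum x_i\bar x_i$ over $k(\sqrt{-1})/k$.

All three groups are absolutely almost simple and simply connected. They are compact at the real place and isotropic at every finite place. At the complex place they give the simply connected Lie groups
$$G_0=\operatorname{Spin}_6(\mathbb C),\qquad G_1=\operatorname{SL}_6(\mathbb C),\qquad G_2=\operatorname{Spin}_7(\mathbb C).$$

Fix matrix realizations over $k$. For a finite set $\Sigma$ of finite places, let $\mathcal O_\Sigma$ be the ring of $\Sigma$-integers. We use the following classical facts, where $\mathbf G$ is any of the three groups and $v$ is a finite place.

**(A1)** $\mathbf G(\mathcal O_\Sigma)$ is a finitely generated cocompact lattice in $\mathbf G(\mathbb C)\times\prod_{v\in\Sigma}\mathbf G(k_v)$ [PR, §5.4].

**(A2)** If any one factor $\mathbf G(k_v)$ is omitted, this lattice is dense in the product of the others. This is strong approximation [PR, §7.4].

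**(A3)** $\mathbf G(k_v)$ is perfect, and each of its proper normal subgroups is central [PR, §7.2]. Every proper normal subgroup of $\mathbf G_1(k)$ or $\mathbf G_2(k)$ is central ([Kn] and [PR, Chapter 9]).

**(A4)** If $-1$ is a square in $k_v$, then $\mathbf G$ splits over $k_v$ and has rank at least 3. Hence $\mathbf G(k_v)$ has property (T) [BHV, §1.6].

**(A5)** $\mathbf G(k_v)$ acts properly and cocompactly by isometries on its Bruhat–Tits building, a locally finite CAT(0) complex. The centre acts trivially, and every compact subgroup has a nonempty convex fixed set [BT].

Let $\varphi_1:\mathbf G_0\to\operatorname{SO}_6\subset\mathbf G_1$ be the vector representation, and let $\varphi_2:\mathbf G_0\to\mathbf G_2$ be the standard inclusion. In Clifford notation, put $\zeta=e_1e_2\cdots e_6\in\mathbf G_0(k)$. Then:

* $\varphi_1(\zeta)=-I$;
* $\varphi_2(\zeta)$ is not central, since $\zeta$ anticommutes with $e_6e_7$;
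* $\varphi_1(e_1e_2)=\operatorname{diag}(-1,-1,1,1,1,1)$ is not central.

**Lemma 4.** *Let $\mathbf G$ be $\mathbf G_1$ or $\mathbf G_2$, and let $a\in\mathbf G(k)$ be noncentral. For all sufficiently large finite $\Sigma$, the element $a$ normally generates $\mathbf G(\mathcal O_\Sigma)$.*

*Proof.* Choose $\Sigma_0\neq\emptyset$ with $a\in\mathbf G(\mathcal O_{\Sigma_0})$. By (A3), each of the finitely many generators of $\mathbf G(\mathcal O_{\Sigma_0})$ is a product of $\mathbf G(k)$-conjugates of $a^{\pm1}$. Take $\Sigma\supseteq\Sigma_0$ so large that all the conjugating elements are $\Sigma$-integral. The normal closure $\Theta$ of $a$ in $\mathbf G(\mathcal O_\Sigma)$ then contains $\mathbf G(\mathcal O_{\Sigma_0})$.

By (A2), the closure of $\Theta$ in $H=\prod_{v\in\Sigma\setminus\Sigma_0}\mathbf G(k_v)$ is normal. Its intersection with a factor $\mathbf G(k_v)$ contains every commutator $[a,h]$ with $h\in\mathbf G(k_v)$. These are not all central, since otherwise $h\mapsto[a,h]$ would be a nontrivial homomorphism from a perfect group to its centre. By (A3), the closure contains every factor, so $\Theta$ is dense in $H$.

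The group $\mathbf G(\mathcal O_{\Sigma_0})$ is the preimage in $\mathbf G(\mathcal O_\Sigma)$ of an open subgroup of $H$. Hence $\mathbf G(\mathcal O_\Sigma)=\Theta\cdot\mathbf G(\mathcal O_{\Sigma_0})=\Theta$. ∎

Fix a finite $\Sigma$ so large that the groups $\Gamma_\alpha=\mathbf G_\alpha(\mathcal O_\Sigma)$ satisfy the following conditions.

* $\zeta,e_1e_2\in\Gamma_0$, and $\varphi_\alpha(\Gamma_0)\subseteq\Gamma_\alpha$ for $\alpha=1,2$.
* $\varphi_2(\zeta)$ normally generates $\Gamma_2$, and $\varphi_1(e_1e_2)$ normally generates $\Gamma_1$.
* $\Sigma$ contains $d+1$ distinct places $v_0,\dots,v_d$ at which $-1$ is a square.

### 3.2. The spaces and the gluing maps

Let $Y_\alpha$ be the product of the buildings of $\mathbf G_\alpha(k_v)$ over $v\in\Sigma$. Define
$$\widetilde B_0=G_0\times Y_0\times\mathbb R,\qquad B_0=(\Gamma_0\times\mathbb Z)\backslash\widetilde B_0,$$
$$\widetilde B_\alpha=G_\alpha\times Y_\alpha,\qquad B_\alpha=\Gamma_\alpha\backslash\widetilde B_\alpha\qquad(\alpha=1,2).$$
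Here $\Gamma_\alpha$ acts diagonally on $G_\alpha\times Y_\alpha$, and $\mathbb Z$ translates $\mathbb R$. The actions are free because $\Gamma_\alpha$ embeds in $G_\alpha$. They are properly discontinuous and cocompact by (A1) and (A5). So the three quotients are compact, with fundamental groups $\Gamma_0\times\mathbb Z$, $\Gamma_1$ and $\Gamma_2$.

For $\alpha=1,2$ there is a $\varphi_\alpha$-equivariant Lipschitz map $\iota_\alpha:Y_0\to Y_\alpha$. To construct it, work at one place $v$, by induction over the finitely many orbits of simplices of the barycentric subdivision. The stabilizer $U$ of a simplex is compact and fixes it pointwise. Its boundary is therefore already mapped into the convex fixed set of $\varphi_\alpha(U)$. Cone off the boundary by geodesics from a point of that fixed set, and extend equivariantly.

Put
$$z(\theta)=\operatorname{diag}(e^{\pi i\theta}I_3,\ e^{-\pi i\theta}I_3)\in G_1,$$
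so that $z(1)=-I$. Define
$$\tilde f_1(g,y,\theta)=(\varphi_1(g)z(\theta),\ \iota_1y),\qquad \tilde f_2(g,y,\theta)=(\varphi_2(g),\ \iota_2y).$$
The element $-I\in\Gamma_1$ is central and acts trivially on $Y_1$. Hence these maps descend to maps $f_\alpha:B_0\to B_\alpha$, and on fundamental groups
$$f_{1*}(\gamma,n)=(-I)^n\varphi_1(\gamma),\qquad f_{2*}(\gamma,n)=\varphi_2(\gamma).$$

**Lemma 5.** *The pushout of $\pi_1B_1\leftarrow\pi_1B_0\to\pi_1B_2$ is trivial.*

*Proof.* The generator of $\mathbb Z$ identifies $-I\in\Gamma_1$ with the identity. In the pushout we therefore have $\varphi_2(\zeta)=\varphi_1(\zeta)=1$, so $\Gamma_2$ has trivial image. Then $\varphi_1(e_1e_2)=\varphi_2(e_1e_2)=1$, so $\Gamma_1$ has trivial image too. ∎

## 4. Stretching the metrics

The three groups were chosen because they act transitively on manifolds of the same real dimension, namely 10:
$$M_0=\Big\{x\in\mathbb C^6:\sum x_i^2=1\Big\},\qquad M_1=\mathbb{CP}^5,\qquad M_2=\Big\{[x]\in\mathbb{CP}^6:\sum x_i^2=0\Big\}.$$
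The maps $j_1(x)=[x]$ and $j_2(x)=[x:\sqrt{-1}]$ are $\varphi_\alpha$-equivariant local diffeomorphisms $j_\alpha:M_0\to M_\alpha$.

Put $m_0=(1,0,\dots,0)$ and $m_\alpha=j_\alpha(m_0)$. Let $q_\alpha:\widetilde B_\alpha\to M_\alpha$ send a point with first coordinate $g$ to $gm_\alpha$. Since $z(\theta)$ fixes $m_1$,
$$q_\alpha\circ\tilde f_\alpha=j_\alpha\circ q_0\qquad(\alpha=1,2).\tag{1}$$

We drop the index $\alpha$ when discussing one space. Let $\mathfrak p\subset\mathfrak g$ be the Lie algebra of the stabilizer of $m$. Fix a real inner product on $\mathfrak g$ and put $\mathfrak q=\mathfrak p^\perp$. For $t\ge1$, give $G$ the left-invariant Riemannian metric
$$\|\xi\|_t^2=\|\xi_{\mathfrak p}\|^2+t^2\|\xi_{\mathfrak q}\|^2.$$

In the building at $v$, fix the $\mathbf G(k_v)$-orbit $V_v$ of a vertex. Scale the building so that every point is within distance 1 of $V_v$.

Let $\rho_t$ be the maximum of the distances in the factors of $\widetilde B$, counting each building as a separate factor. We also write $\rho_t$ for the quotient metric on $B$. Note that $\rho_t\ge\rho_1$.

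**Lemma 6.** *There is $0<r_0\le1/2$ such that the following hold for all $t\geq1$.*

*(a) Balls of radius $2r_0$ in $\widetilde B$ project isometrically to $B$. Every nonempty finite intersection of open balls of radius at most $r_0$ in $B$ is contractible.*

*(b) For $0<r<R$, every $R$-ball in $\widetilde B$ or $B$ is covered by $O_{r,R}(1)$ balls of radius $r$.*

*Proof.* Since $[\mathfrak p,\mathfrak p]\subseteq\mathfrak p$,
$$\|[\xi,\xi']\|_t\le\|[\xi_{\mathfrak p},\xi'_{\mathfrak p}]\|+t\|[\xi_{\mathfrak q},\xi']\|+t\|[\xi_{\mathfrak p},\xi'_{\mathfrak q}]\|\lesssim\|\xi\|_t\|\xi'\|_t.$$
So the structure constants in a $\|\cdot\|_t$-orthonormal basis are bounded independently of $t$.

For a fixed small $\delta$, the Lie exponential is injective on $\{\|\xi\|_t<\delta\}\subseteq\{\|\xi\|_1<\delta\}$. Its left-trivialized differential is $(1-e^{-\operatorname{ad}\xi})/\operatorname{ad}\xi$. In these coordinates the metrics are therefore uniformly close to Euclidean, with uniformly bounded derivatives of each order. It follows that balls in $G$ below a fixed radius are strongly convex and uniformly bi-Lipschitz to Euclidean domains.

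Small balls in $\widetilde B$ are thus products of convex sets, and so are their intersections. Nontrivial deck transformations have $\rho_1$-displacement bounded below, hence also $\rho_t$-displacement bounded below. This proves (a).

The charts give (b) for small balls in $G$. In a length space, a bound for covering $2r$-balls by $r$-balls iterates to any fixed radius. The other factors are proper, cocompact and independent of $t$. ∎

Let $N(A)$ be the least number of closed unit $\rho_t$-balls needed to cover $A$. By Lemma 6(b), replacing $A$ by a neighbourhood of fixed radius increases $N(A)$ by at most a constant factor.

**Lemma 7.** *We have $N(B_\alpha)\asymp t^{10}$. The maps $f_1,f_2$ are Lipschitz uniformly in $t$, and $N(f_\alpha^{-1}A)\lesssim N(A)$ for all $A\subseteq B_\alpha$.*

*Proof.* Fix a Riemannian metric on $M$, and let $n(\cdot)$ count balls of radius $1/t$ needed to cover a subset of $M$. Fix a compact set $Q\subset\widetilde B$ that has nonempty interior and maps onto $B$. Writing $\widetilde A$ for the preimage of $A$, we claim that
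$$N(A)\asymp N(\widetilde A\cap Q)\asymp n\big(q(\widetilde A\cap Q)\big).\tag{2}$$

The first comparison holds because only $O(1)$ translates of a unit ball meet $Q$, by proper discontinuity and $\rho_t\ge\rho_1$.

For the second, a unit ball meeting $Q$ lies in a fixed compact set. There the differential of $g\mapsto gm$ has norm $O(1/t)$, so the image of the ball has diameter $O(1/t)$. Conversely, cover the projection of $Q$ to $G$ by finitely many compact coordinate boxes in which $g\mapsto gm$ is a projection $(u,x)\mapsto x$. In these boxes the $t$-metric is $O(|du|+t|dx|)$. Thus the preimage in $Q$ of a $1/t$-ball is covered by $O(1)$ unit balls. This proves (2).

Taking $A=B$ gives $N(B)\asymp t^{10}$. Next choose $Q_\alpha\supseteq\tilde f_\alpha(Q_0)$. The compact set $q_0(Q_0)$ is a finite union of sets on which $j_\alpha$ is bi-Lipschitz. Hence (1) and (2) give $N(f_\alpha^{-1}A)\lesssim N(A)$.

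Finally, a fixed linear map $\mathfrak g_0\to\mathfrak g_\alpha$ taking $\mathfrak p_0$ into $\mathfrak p_\alpha$ is bounded for the $t$-norms, uniformly in $t$. This applies to $d\varphi_2$ and to the compact family $\operatorname{Ad}(z(\theta))^{-1}d\varphi_1$. Also $z'(0)\in\mathfrak p_1$, and the maps $\iota_\alpha$ are Lipschitz. These facts give the Lipschitz bound. ∎

## 5. Small sets can be avoided

For spaces $U'\subseteq U\subseteq W$, say that *$(W,U')$ compresses into $U$* if every map $(P,P_0)\to(W,U')$ is homotopic rel $P_0$ to a map into $U$. Here $P$ is any finite simplicial complex of dimension at most $d$, and $P_0$ is a possibly empty subcomplex.

**Proposition 8.** *There is $\varepsilon>0$ such that the following holds for each $B=B_\alpha$ and all $t$. Every $A\subseteq B$ with $N(A)\le\varepsilon N(B)$ is contained in a set $A^*$ with $N(A^*)\lesssim N(A)$ such that $(B,B\setminus A^*)$ compresses into $B\setminus A$.*

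This follows by iterating a halving step.

**Lemma 9.** *There are constants $\varepsilon,L>0$ such that, for every nonempty $A\subseteq B$ with $N(A)\le\varepsilon N(B)$, there is $A'\subseteq B$ with the following properties.*

1. *$N(A')\le N(A)/2$.*
2. *If $P$ is a finite complex of dimension at most $d$, every map $h:P\to B\setminus A'$ is homotopic in $B$ to a map avoiding $A$. The homotopy is stationary at every $x$ with $\rho_t(h(x),A)\ge L$.*

*Proof of Proposition 8.* Put $A_0=A$ and $A_{n+1}=A_n'$, stopping when $A_\ell=\emptyset$. Let $A^*$ be the union of the $L$-neighbourhoods of the $A_n$. Then
$$N(A^*)\lesssim\sum_n2^{-n}N(A)\lesssim N(A).$$
A map $(P,P_0)\to(B,B\setminus A^*)$ avoids the empty set $A_\ell$. Deform it to avoid $A_{\ell-1}$, then $A_{\ell-2}$, and so on down to $A_0$. Each homotopy is stationary on $P_0$. ∎

*Proof of Lemma 9.*

**Step 1: commuting random walks.** Let
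$$\widetilde\Omega=G\times\prod_{v\in\Sigma}V_v\subset\widetilde B,$$
with an extra factor $\mathbb Z\subset\mathbb R$ when $B=B_0$. Every point of $B$ is within distance 1 of its image $\Omega$.

Put $\mathcal L=G\times\prod_{v\in\Sigma}\mathbf G(k_v)$. In all three cases $\Omega$ is the quotient of $\Gamma\backslash\mathcal L$ by a product of vertex stabilizers. Haar measure gives a probability measure $\mu$ on $\Omega$, independent of $t$.

For $0\le i\le d$, call the building coordinate at $v_i$ *coordinate $i$*. Join two points of $V_{v_i}$ when their distance is at most 3, including loops. This gives a connected regular graph of finite degree. Let $\Pi_i$ be the operator on functions on $\Omega$ that averages over one random step in coordinate $i$. The $\Pi_i$ commute, fix the constants, and are self-adjoint on $L^2(\Omega)$.

There is $\lambda<1$ such that
$$\|\Pi_iF\|_2\le\lambda\|F\|_2\qquad\text{whenever }\int F\,d\mu=0.\tag{3}$$
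Indeed, by (A2), every $\mathbf G(k_{v_i})$-invariant function in $L^2(\Gamma\backslash\mathcal L)$ is constant. By (A4), the mean-zero subspace has no almost invariant vectors for this group. The operator $\Pi_i$ averages over a compact open symmetric generating set containing the identity. Its norm on the mean-zero subspace is therefore less than 1 [BHV, Appendix G.4].

**Step 2: measure and covering numbers.** For $y\in\Omega$, let $O_y\subseteq\Omega$ consist of the points obtained by moving only the $G$-coordinate of $y$, by $t$-distance less than $r_0$. By Lemma 6(a) and left invariance, all $O_y$ have the same measure $u_t$. If $\rho_t(y,y')\ge1$, then $O_y$ and $O_{y'}$ are disjoint. Taking a maximal 1-separated subset of any $E\subseteq\Omega$ gives
$$u_tN(E)\le\mu\Big(\bigcup_{y\in E}O_y\Big).\tag{4}$$
In particular $u_tN(B)\lesssim1$.

Put $A^{[c]}=\{y\in\Omega:\rho_t(y,A)\le c\}$. By Lemma 6(b), the part of $\Omega$ in a ball of radius 5 is covered by $O(1)$ sets $O_y$. Hence
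$$\mu(A^{[4]})\lesssim u_tN(A)\lesssim\varepsilon.\tag{5}$$

**Step 3: the set $A'$.** Let $\eta>0$ be a constant to be fixed in Step 4, independently of $R$, $A$ and $t$. For an integer $R\ge1$, put
$$J=\{j\in\{0,\dots,R\}^{d+1}:\max_i j_i=R\},\qquad \Psi_c=\sum_{j\in J}\Pi_0^{j_0}\cdots\Pi_d^{j_d}\,\mathbf 1_{A^{[c]}}.$$
Let $E=\{y\in\Omega:\Psi_3(y)\ge\eta\}$. Define $A'$ to be the union of the closed 3-balls centred in $E$.

The walks do not change the $G$-coordinate, so $\Psi_4\ge\Psi_3(y)$ everywhere on $O_y$. Each term of $\Psi_4$ contains some factor $\Pi_i^R$, so (3) gives
$$\big\|\Psi_4-|J|\mu(A^{[4]})\big\|_2\le|J|\lambda^R\mu(A^{[4]})^{1/2}.$$
Suppose $|J|\mu(A^{[4]})\le\eta/2$. Then (4) and Chebyshev's inequality give
$$u_tN(E)\le\mu\{\Psi_4\ge\eta\}\le4\eta^{-2}|J|^2\lambda^{2R}\mu(A^{[4]}).$$
By (5), it follows that
$$N(A')\le C_1\eta^{-2}(R+1)^{2d+2}\lambda^{2R}N(A),$$
with $C_1$ independent of $R$ and $\eta$.

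Choose $R$ so that the coefficient of $N(A)$ is at most $1/2$. Then use (5) to choose $\varepsilon$ so that $|J|\mu(A^{[4]})\le\eta/2$. This proves property 1.

**Step 4: choosing the walks.** Take a maximal 1-separated subset of $\Omega$, and let $\mathcal N\subset\widetilde\Omega$ be its preimage. It is $r_0$-separated, and every point of $\widetilde B$ is within distance 2 of it.

For $a\in\mathcal N$ and $0\le i\le d$, choose a random walk
$$w_{a,i}(0),\dots,w_{a,i}(R)$$
in $V_{v_i}$, starting at coordinate $i$ of $a$. Make the choices independently for each $i$ and for one $a$ in each deck orbit, and extend them equivariantly.

A *cluster* is a tuple $\mathbf a=(a_0,\dots,a_d)\in\mathcal N^{d+1}$ with pairwise distances at most 5; repetitions are allowed. For $j\in\{0,\dots,R\}^{d+1}$, let $y(\mathbf a,j)$ be obtained from $a_0$ by replacing coordinate $i$ with $w_{a_i,i}(j_i)$, for each $i$. The point $y(\mathbf a,0)$ is not random.

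Say that $\mathbf a$ *fails* if $y(\mathbf a,j)$ projects into $A^{[3]}$ for some $j\in J$. The $d+1$ walks involved have different indices $i$, so they are independent. Therefore
$$\Pr[\mathbf a\text{ fails}]\le\Psi_3(y(\mathbf a,0)),$$
where $\Psi_3$ is lifted to $\widetilde\Omega$.

Failure depends only on the deck orbit of the cluster, and there are finitely many such orbits. By Lemma 6(b), each independently chosen walk is involved in $O(1)$ of them. Thus each failure event is mutually independent of all but $\Delta$ others, where $\Delta$ does not depend on $R$, $A$ or $t$.

Set $\eta=1/(e(\Delta+1))$. By the Lovász local lemma [AS], we can fix the walks so that
$$\text{no cluster with }\Psi_3(y(\mathbf a,0))<\eta\text{ fails.}\tag{6}$$

**Step 5: the homotopy.** Let $h:P\to B\setminus A'$. Pull back the cover of $B$ to obtain an equivariant map $\tilde h:\widetilde P\to\widetilde B$. Subdivide $P$ so that each simplex of $\widetilde P$ has image of diameter at most 1. After one further barycentric subdivision, the vertices are coloured by $0,\dots,d$, with distinct colours on each simplex. Equivariantly assign to each vertex $u$ of $\widetilde P$ a point $a(u)\in\mathcal N$ within distance 2 of $\tilde h(u)$.

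Let $\sigma$ be a simplex of $\widetilde P$. For each colour $i$ occurring in $\sigma$, let $a_i$ be the point assigned to its vertex of that colour. For the missing colours, repeat one of these points. This gives a cluster $\mathbf a$.

For $x\in\sigma$, every $a_i$ is within distance 3 of $\tilde h(x)$. Since $\rho_t$ is a maximum metric, so is $y(\mathbf a,0)$. As $h(x)\notin A'$, we have $\Psi_3(y(\mathbf a,0))<\eta$. By (6), $\mathbf a$ does not fail.

Let $\ell_i^x$ be the piecewise geodesic path that starts at coordinate $i$ of $\tilde h(x)$ and visits $w_{a_i,i}(0),\dots,w_{a_i,i}(R)$ in order. Parametrize it by $[0,1]$, giving equal time to its $R+1$ segments. It depends continuously on $x$ and has length at most $3R+3$. Each of its points is within distance 3 of some $w_{a_i,i}(j)$.

Let $\beta_i(x)$ be the barycentric coordinate of colour $i$, taken to be zero for a missing colour, and put
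$$s_i(x)=\beta_i(x)\big/\max_l\beta_l(x).$$
Set $L=3R+4$. Choose a continuous $\chi:P\to[0,1]$ that equals 1 where $\rho_t(h(x),A)\le L-1$ and 0 where $\rho_t(h(x),A)\ge L$. For $\tau\in[0,1]$, define $\tilde h_\tau(x)$ by replacing coordinate $i$ of $\tilde h(x)$ with
$$\ell_i^x\big(\tau\chi(x)s_i(x)\big),\qquad 0\le i\le d.$$
Coordinate $i$ does not move when $\beta_i(x)=0$, so these formulas agree on common faces. They are equivariant, and so define a homotopy $h_\tau$ of $h$. It is stationary where required.

It remains to check that $h_1$ avoids $A$. If $\chi(x)<1$, then $h(x)$ is at distance more than $3R+3$ from $A$ and moves by at most $3R+3$. If $\chi(x)=1$, then since some $s_i(x)$ equals 1, the point $\tilde h_1(x)$ is within distance 3 of $y(\mathbf a,j)$ for some $j\in J$. The projection of that point is at distance more than 3 from $A$, because $\mathbf a$ does not fail. In both cases $h_1(x)\notin A$. ∎

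## 6. Simply connected complexes of bounded degree

Say that a family of finite complexes $Z$ *avoids small sets* if there is $\varepsilon>0$ with the following property. Every $S\subseteq Z(0)$ with $|S|\le\varepsilon|Z(0)|$ is contained in a set $T$ with $|T|\lesssim|S|$ such that $(Z,Z-T)$ compresses into $Z-S$.

**Proposition 10.** *There are a finite simply connected complex $K$, bounded-degree complexes $Z_t$ with $\Theta(t^{10})$ vertices that avoid small sets, and simplicial homotopy equivalences $p_t:Z_t\to K$.*

We will use the standard compression criterion:

**(C)** If a map $(P,P_0)\to(W,U)$ is homotopic through maps of pairs to a map into $U$, then it is homotopic rel $P_0$ to a map into $U$.

It holds because $P\times[0,1]$ deformation retracts onto $P\times\{1\}\cup P_0\times[0,1]$.

*Proof.* **Construction.** Multiply the metric on $B_0$ by a fixed large constant, so that $f_1$ and $f_2$ are $\frac1{10}$-Lipschitz for all $t$. This changes covering numbers only by bounded factors.

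For $r\le r_0/10$, choose a maximal $r$-separated set in each $(B_\alpha,\rho_t)$. Let $U_v$ be the open $10r$-ball about a point $v$ of this set, and let $W_\alpha$ be the nerve of these balls. By Lemma 6(a) and the nerve theorem [H, §4.G], a partition of unity gives a homotopy equivalence $\kappa:B_\alpha\to W_\alpha$.

For $v\in W_0(0)$, choose $g_\alpha(v)\in W_\alpha(0)$ within distance $r$ of $f_\alpha(v)$. Then $f_\alpha(U_v)\subseteq U_{g_\alpha(v)}$. So $g_\alpha$ is simplicial, and $g_\alpha\kappa\simeq\kappa f_\alpha$ by a straight-line homotopy.

For $\alpha=1,2$, define the simplicial mapping cylinder $\mathcal C_\alpha$ on the vertex set $W_0(0)\sqcup W_\alpha(0)$. Its simplices are the sets $\sigma\sqcup\tau$ with $\sigma\in W_0$ and $g_\alpha(\sigma)\cup\tau\in W_\alpha$, where either part may be empty. The simplicial map
$$\varrho_\alpha=g_\alpha\sqcup\mathrm{id}:\mathcal C_\alpha\to W_\alpha$$
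is a deformation retraction by the straight-line homotopy. Put
$$Z(t,r)=\mathcal C_1\cup_{W_0}\mathcal C_2.$$
By van Kampen's theorem and Lemma 5, this complex is simply connected.

Now fix $r=r_0/1000$, and set $Z_t=Z(t,r)$ and $K=Z(1,100r)$. By Lemmas 6 and 7, the three nerves in $Z_t$ have bounded degree and $\Theta(t^{10})$ vertices each. The preimage estimate of Lemma 7 shows that $g_\alpha$ has vertex fibres of bounded size. Hence $Z_t$ has bounded degree.

**The map to $K$.** Send each vertex $v$ of $Z_t$ to a vertex $p_t(v)$ of $K$ in the same space $B_\alpha$, within $\rho_1$-distance $100r$. Since $\rho_1\le\rho_t$, the ball $U_v$ lies in the $1000r$-ball belonging to $p_t(v)$. On each nerve, $p_t$ is therefore a refinement map. It commutes with the maps $\kappa$ up to homotopy, so it is a homotopy equivalence.

Consider a simplex $\sigma\sqcup\tau$ of $\mathcal C_\alpha$, and choose $x$ in all the balls indexed by $g_\alpha(\sigma)\cup\tau$. In the metric $\rho_1$, the points of $p_t(\tau)$ are within $110r$ of $x$. The images of $p_t(\sigma)$ under the gluing map of $K$ are within $100r+10r+11r$ of $x$. Both bounds are less than $1000r$, so $p_t$ is simplicial on $\mathcal C_\alpha$.

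Thus $p_t$ is a homotopy equivalence on $\mathcal C_1$, on $\mathcal C_2$ and on their intersection. Hence it is a homotopy equivalence on $Z_t$.

**Each nerve avoids small sets.** Write $W=W_\alpha$ and $B=B_\alpha$. Since intersections of the balls are contractible, there is a map $\nu:W\to B$ sending each barycentric simplex $\sigma_0\subset\dots\subset\sigma_l$ into $\bigcap_{v\in\sigma_0}U_v$. Both $\kappa\nu$ and the identity send this simplex into the closed star of $\sigma_0$. Closed stars are contractible, so induction over skeleta gives a homotopy $\kappa\nu\simeq\mathrm{id}$ carried by these stars.

Given a small set $S\subseteq W(0)$, apply Proposition 8 to $A=\bigcup_{v\in S}U_v$, and put
$$T=\{v:U_v\cap A^*\ne\emptyset\}.$$
Then $|T|\lesssim N(A^*)\lesssim|S|$, and $T$ contains $S$ and all its neighbours. Moreover,
$$\nu(W-T)\subseteq B\setminus A^*,\qquad\kappa(B\setminus A)\subseteq W-S,$$
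and the homotopy $\kappa\nu\simeq\mathrm{id}$ keeps $W-T$ inside $W-S$.

For $h:(P,P_0)\to(W,W-T)$, deform $\nu h$ rel $P_0$ into $B\setminus A$ and apply $\kappa$. By (C), $h$ itself deforms rel $P_0$ into $W-S$.

**The union avoids small sets.** Let $S\subseteq Z_t(0)$ be small. For $\alpha=1,2$, put $S_\alpha=\varrho_\alpha(S\cap\mathcal C_\alpha)$, and let $T_\alpha$ be the set just constructed for $S_\alpha$ in $W_\alpha$. Put
$$S_0=g_1^{-1}(T_1)\cup g_2^{-1}(T_2),$$
and let $T_0$ be the corresponding set in $W_0$. All these sets have size $O(|S|)$, and the three nerves have comparable sizes. So the required smallness conditions hold when $|S|/|Z_t(0)|$ is small enough. Set $T=T_0\cup T_1\cup T_2$, which contains $S$.

Let $h:(P,P_0)\to(Z_t,Z_t-T)$. By simplicial approximation and (C), we may assume $h$ is simplicial. Put $P_\alpha=h^{-1}(\mathcal C_\alpha)$ for $\alpha=1,2$, and $P_{12}=P_1\cap P_2$.

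First deform $h|_{P_{12}}$ inside $W_0$ into $W_0-S_0$, keeping $P_0\cap P_{12}$ fixed. Extend this homotopy over each $P_\alpha$, inside $\mathcal C_\alpha$ and keeping $P_0$ fixed. The subcomplex $P'_\alpha=P_{12}\cup(P_0\cap P_\alpha)$ is now mapped into
$$\mathcal C_\alpha-\varrho_\alpha^{-1}(T_\alpha)\subseteq\mathcal C_\alpha-S.$$
The deformation retraction preserves the left-hand side, and $\varrho_\alpha h|_{P_\alpha}$ deforms rel $P'_\alpha$ into $W_\alpha-S_\alpha$. By (C), $h|_{P_\alpha}$ deforms rel $P'_\alpha$ into $\mathcal C_\alpha-S$. The two deformations are stationary on $P_{12}$, so they combine to give the required deformation of $h$. ∎

## 7. Proof of Theorem 1

Write $Z=Z_t$ and $p=p_t$. Let $\mathcal E\to K$ be the path fibration. Because $p$ is a homotopy equivalence, the total space of $p^*\mathcal E\to Z$ is contractible. We replace its fibres by finite complexes chosen independently of $t$.

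A map is called *$d$-connected* if it is bijective on $\pi_i$ for $i<d$ and surjective on $\pi_d$, for all base points.

### 7.1. Finite fibres

The fibre $\Omega K$, the loop space of $K$, is a connected H-space. Its homotopy groups are finitely generated by Serre's theorem. It is therefore weakly equivalent to a CW complex with finite skeleta [MP, §4.5]. This is where we use that $K$ is simply connected.

For a closed simplex $\sigma$ of $K$, let $\operatorname{Sec}(\sigma)$ be the space of sections of $\mathcal E$ over $\sigma$. Evaluation at any point of $\sigma$ is a homotopy equivalence from $\operatorname{Sec}(\sigma)$ to the fibre.

We construct finite regular cell complexes $F(\sigma)$ and $d$-connected maps
$$s_\sigma:F(\sigma)\to\operatorname{Sec}(\sigma).$$
For $\sigma\subset\tau$, the complex $F(\tau)$ will be a subcomplex of $F(\sigma)$, with $s_\sigma(y)=s_\tau(y)|_\sigma$ for $y\in F(\tau)$.

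Proceed by descending induction on $\dim\sigma$, using new cells at each step. The maps already constructed give a map
$$\bigcup_{\tau\supsetneq\sigma}F(\tau)\longrightarrow\operatorname{Sec}(\sigma).$$
Up to homotopy, it factors through a finite simplicial complex with a $d$-connected map to $\operatorname{Sec}(\sigma)$: take a simplicial model of a sufficiently high skeleton. Let $F(\sigma)$ be a mapping cylinder of the first map in this factorization. It can be taken regular by simplicial approximation, with a collar to absorb the subdivision. The homotopy defines $s_\sigma$.

Put $F=\bigcup_\sigma F(\sigma)$. This finite complex does not depend on $t$.

### 7.2. The complexes

Let $\Delta^d$ be the standard simplex, and define the regular cell complex
$$\widehat X=\bigcup_{\sigma\in Z}\sigma\times F(p\sigma)\times\Delta^d\ \subseteq\ Z\times F\times\Delta^d.$$
Let $X_t$ be the $d$-skeleton of its barycentric subdivision. The factor $\Delta^d$ ensures that $X_t$ is pure of dimension $d$. Since $F$ is fixed and $Z$ has bounded degree, $X_t$ has bounded degree and $\Theta(t^{10})$ vertices.

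Evaluation of sections gives a map over $Z$,
$$\psi:\widehat X\to p^*\mathcal E,\qquad\psi(x,y,w)=\big(x,\ s_{p\sigma}(y)(p(x))\big)\quad(x\in\sigma).$$

**Lemma 11.** *For every subcomplex $Z'\subseteq Z$, the restriction $\psi:\widehat X|_{Z'}\to p^*\mathcal E|_{Z'}$ is $d$-connected.*

*Proof.* Add the simplices of $Z'$ one at a time, each after its faces. Adding $\sigma$ attaches $\sigma\times F(p\sigma)\times\Delta^d$ to the source, and $p^*\mathcal E|_\sigma$ to the target, along their parts over $\partial\sigma$. Both attachments are homotopy pushouts.

On the attached pieces, and on their parts over $\partial\sigma$, the map is a map of fibrations that is $d$-connected on fibres. It is therefore $d$-connected. A map of homotopy pushouts that is $d$-connected on all three pieces is $d$-connected [tD, §6.7]. ∎

### 7.3. Homotopy expansion

The vertices of $X_t$ are the cells of $\widehat X$, and each lies over a simplex of $Z$. Given $S\subseteq X_t(0)$, let $\bar S\subseteq Z(0)$ consist of all vertices of the simplices underlying $S$. Then $|\bar S|\lesssim|S|$.

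Let $\varepsilon$ be the constant for which $Z$ avoids small sets. If $|\bar S|>\varepsilon|Z(0)|$, take $T=X_t(0)$, which then has size $O(|S|)$.

Otherwise, Proposition 10 gives $\bar T\supseteq\bar S$ with $|\bar T|\lesssim|S|$ such that $(Z,Z-\bar T)$ compresses into $Z-\bar S$. Let $T$ consist of the cells whose underlying simplex meets $\bar T$. Then $T\supseteq S$ and $|T|\lesssim|S|$.

Put $P_0=(X_t-T)^{(d-1)}$, which we may assume is nonempty. It lies over $Z-\bar T$. Let $P$ be the cone over $P_0$, so $\dim P\le d$. Since $p^*\mathcal E$ is contractible, $\psi|_{P_0}$ extends to a map $P\to p^*\mathcal E$. Its projection is a map
$$(P,P_0)\to(Z,Z-\bar T).$$
Deform this projection rel $P_0$ into $Z-\bar S$, and lift the deformation rel $P_0$ to the fibration $p^*\mathcal E$. This shows that $\psi|_{P_0}$ is null-homotopic in $p^*\mathcal E|_{Z-\bar S}$.

A $d$-connected map is surjective on components, and injective on homotopy classes of maps from complexes of dimension less than $d$. By Lemma 11, the inclusion of $P_0$ is therefore null-homotopic in $\widehat X|_{Z-\bar S}$. By cellular approximation, the null-homotopy can be taken in the $d$-skeleton of the barycentric subdivision of $\widehat X|_{Z-\bar S}$. That skeleton is contained in $X_t-S$.

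Hence $(X_t-T)^{(d-1)}\hookrightarrow X_t-S$ is null-homotopic, with $|T|\le C|S|$ for a constant $C$ independent of $t$ and $S$. This proves Theorem 1. ∎
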